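# Basis pursuit is never optimal: polynomial-time sparse recovery beyond the strong and weak ℓ₁ thresholds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Khajehnejad, Xu, Avestimehr and Hassibi asked whether a polynomial-time algorithm can have a larger strong threshold than ℓ₁ minimization for Gaussian measurements. We show that the answer is yes at every undersampling ratio. The comparison is with the true ℓ₁ threshold, for which we also obtain a variational formula. The same decoder exceeds the weak threshold with no assumption on the amplitudes. It also corrects a fraction 0.3 of adversarial errors in Gaussian codes of small constant rate, where linear programming cannot pass about 0.239.

## 1. Introduction

Fix $\delta\in(0,1)$, let $m=\lceil\delta n\rceil$, and let $A$ be an $m\times n$ matrix of independent standard Gaussians. We want to recover a $k$-sparse vector $x$ from $y=Ax$, where $k=\lfloor\mu n\rfloor$. Throughout, "w.h.p." means with probability tending to 1 as $n\to\infty$, and $G$ is a standard normal variable.

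Basis pursuit minimizes $\|z\|_1$ subject to $Az=y$. Its **strong threshold** $\mu_S(\delta)$ is the supremum of the $\mu$ for which, w.h.p., it recovers all $k$-sparse vectors. Its **weak threshold** $\mu_W(\delta)$ is the corresponding quantity for a prescribed support and sign pattern. It is the solution $\mu$ of
$$\delta=\min_{\lambda\ge0}\big\{\mu(1+\lambda^2)+(1-\mu)\,\mathbb E(|G|-\lambda)_+^2\big\};\tag{1}$$
see [3, 6]. Whether a polynomial-time algorithm can improve these thresholds is asked in [1] and again in [2].

### Previous results

**Strong threshold.** Candès and Tao [4] and Donoho [3] proved that $\mu_S>0$. Donoho's explicit curve is a lower bound for $\mu_S$, later improved by Stojnic [5]. Beating such a curve therefore does not show that an algorithm beats basis pursuit.

Dwork, McSherry and Talwar [7] found the limiting value $0.239\ldots$ as $\delta\to1$. Global $\ell_p$ minimization with $p<1$ does better in that limit [8], but is not known to be tractable. List-decodable regression [9] tolerates more errors, but its guarantees use superlinearly many samples and do not apply at fixed $\delta$. I know of no earlier polynomial-time algorithm proved to exceed $\mu_S(\delta)$ at any fixed $\delta$.

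**Weak threshold.** Two-step reweighting improves $\mu_W$ for certain amplitude distributions [1, 2]. Donoho, Johnstone and Montanari [6] improve it by message passing with minimax shrinkage. Their guarantee is small mean squared error for signals independent of $A$.

### New results

Section 2 defines a deterministic decoder $\mathcal D_R$ with an integer parameter $R$. Its input is $(A,y,k)$. It solves $O_R(n\log n)$ least squares and symmetric eigenvalue problems, whatever the dynamic range of $x$.

**Theorem 1 (strong threshold).** For every $\delta\in(0,1)$ there are $\mu>\mu_S(\delta)$ and $R$ such that, w.h.p., $\mathcal D_R$ exactly recovers every $\lfloor\mu n\rfloor$-sparse vector, while basis pursuit does not.

**Theorem 2 (an explicit gap).** There is $\delta_0<1$ such that for every $\delta\in(\delta_0,1)$ and a suitable $R$, w.h.p. $\mathcal D_R$ exactly recovers every $\lfloor0.3n\rfloor$-sparse vector.

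Equivalently, the random real code $\ker A$, of constant rate $1-\delta$, can be decoded from $0.3n$ adversarial errors.

**Theorem 3 (weak threshold).** For every $\delta\in(0,1)$ there are $\mu>\mu_W(\delta)$ and $R$ such that, for every deterministic sequence of $\lfloor\mu n\rfloor$-sparse vectors, $\mathcal D_R$ recovers the vector exactly w.h.p. If $2\mu_W(\delta)<\delta$, then w.h.p. it simultaneously recovers all such vectors with a prescribed support and sign pattern.

Theorem 1 uses the recently proved free energy formula for the spherical perceptron [10], stated in Section 5. Theorems 2 and 3 use only classical tools. The proofs use compactness, so they give no explicit value for $R$, $\delta_0$, or the gains in Theorems 1 and 3. The decoder is not claimed to be practical.

**Idea of the proof.** Given a feasible point $z$, the decoder looks for a kernel direction correlated with the error $h=z-x$. If it finds none, then the coordinates of $h$ have conditional mean zero given those of $z$, and their conditional variances satisfy an inequality. Near an ℓ₁ threshold, the mean condition forces $h$ to be almost extremal for the null space property. The variance condition then forces the conditional variance to be constant on the support of $z$. This is impossible, because extremal vectors have light tails and many small nonzero entries.

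The use of data-dependent weights to expose a hidden direction goes back to principal Hessian directions [11]. Here the weights are chosen by an adversary who knows $A$; Lemma 6 handles this.

### Notation and standard facts

The kernel $N=\ker A$ is a uniformly random subspace of dimension $d=n-m$. The norm $\|\cdot\|$ is Euclidean. Put
$$\Lambda_S(h)=\|h_S\|_1-\|h_{S^c}\|_1 .$$
The null space property says that basis pursuit recovers all $k$-sparse vectors if and only if $\Lambda_S(h)<0$ for all nonzero $h\in N$ and all $|S|\le k$.

The kernel vector supported on the first $m+1$ coordinates has a uniformly random direction. W.h.p. its largest $0.24m$ entries carry more than half of its ℓ₁ norm. Hence $0<\mu_S\le0.24\,\delta$.

We use three standard facts.

* **(F1)** (Gordon [12].) Fix $c>0$. If a closed set $K\subset S^{n-1}$ has Gaussian width at most $(1-c)\sqrt m$, then $\mathbb P(N\cap K\neq\emptyset)\to0$, uniformly in $K$.
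* **(F2)** (Concentration on $SO(n)$ [13].) Suppose that, for a fixed $d$-dimensional $N_0$, the map $O\mapsto F(ON_0)$ is $L$-Lipschitz in Frobenius norm, and that $\mathbb P(F(N)\le0)\ge1/2$. Then $\mathbb P(F(N)\ge t)\le Ce^{-cnt^2/L^2}$, with absolute constants.
* **(F3)** W.h.p. $\|A\|\le3\sqrt n$. For $2\le l\le m$, an $m\times l$ Gaussian matrix has least singular value at most $t$ with probability at most $\big(et\sqrt m/(m-l+1)\big)^{m-l+1}$ [14, Prop. A.3].

## 2. The decoder

Let $R\ge8$ be a power of two, and let $\sigma(z)$ be the Euclidean distance from $z$ to the $k$-sparse vectors. Let $\mathcal W_R$ be the set of functions $w:(0,1]\to\{1,\dots,R\}$ that are constant on each interval $((j-1)/R,j/R]$. These sets increase with $R$.

Given $z$, sort its coordinates increasingly, breaking ties by index, and set $U_i=\operatorname{rank}(z_i)/n$. The list $\mathcal L(z)$ contains the following unit vectors and their negatives, for each $w\in\mathcal W_R$:

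* the normalized projection of $(w(U_i))_{i\le n}$ onto $N$, if this projection is nonzero;
* orthonormal eigenvectors for the $R$ smallest eigenvalues of the form $\sum_iw(U_i)u_i^2$ on $N$.

The *children* of $z$ are the points $z+\sigma(z)u/R$ with $u\in\mathcal L(z)$.

**Decoder $\mathcal D_R$.** Start at the minimum-norm solution of $Az=y$. Repeat the following round until $\sigma(z)=0$, at most $k\lceil\log_2(4R\sqrt n)\rceil$ times.

1. Among $z$ and its descendants of the first $R^5$ generations, choose $z'$ minimizing $\sigma$.
2. Let $T$ index the $k$ largest entries of $z'$ in magnitude. Replace $z$ by a minimizer of $\|u_{T^c}\|$ subject to $Au=y$.

The proofs are unchanged if we use exact eigenvectors of a form within $1/n$ of the stated one in operator norm. Jacobi's method supplies these. So the decoder needs only polynomially many arithmetic operations, comparisons and square roots.

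**Lemma 4.** Let $x$ be $k$-sparse. Suppose every $z\in x+N$ with $z\ne x$ satisfies

(a) $\|z-x\|\le R\,\sigma(z)$;

(b) $|\langle u,z-x\rangle|\ge\|z-x\|/R$ for some $u\in\mathcal L(z)$.

Then $\mathcal D_R$ outputs $x$.

*Proof.* Write $h=z-x$. Since $\sigma(z)\le\|h\|$, some child has squared error at most
$$\|h\|^2-2\sigma(z)\|h\|/R^2+\sigma(z)^2/R^2\le(1-R^{-4})\|h\|^2.$$
Hence $\sigma(z')\le Re^{-R/2}\sigma(z)\le\sigma(z)/2$. After step 2, the new point satisfies $\sigma\le\min\{\sigma(z'),\|x_{T^c}\|\}$.

Let $a_1\ge a_2\ge\cdots$ be the magnitudes of the entries of $x$. Initially $\sigma\le\sqrt n\,a_1$. Suppose $\sigma\le\sqrt n\,a_j$ with $a_j>0$. After $\lceil\log_2(4R\sqrt n)\rceil$ more rounds, (a) gives $\|z'-x\|\le a_j/4$. Then $T$ contains every $i$ with $|x_i|\ge a_j$, so that round ends with $\sigma\le\sqrt n\,a_{j+1}$. Since $a_{k+1}=0$, the decoder reaches $\sigma=0$, and (a) gives $z=x$. ∎

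**Lemma 5.** If $2\mu<\delta$ and $R$ is large, then w.h.p. (a) holds for all $k$-sparse $x$. If only $\mu<\delta$, the same is true for each deterministic $x$.

*Proof.* Let $T$ index the $k$ largest entries of $z$. The vector $z_T-x$ lies in one of at most $2^n$ deterministic subspaces. In the first case these are the coordinate subspaces of dimension $2k$. In the second they are the spaces $\operatorname{span}(\mathbb R^T,x)$.

All have dimension at most $m-\Omega(n)$. By (F3) and a union bound, w.h.p. $\|Au\|\ge c\sqrt n\|u\|$ on all of them. Since $A(z_T-x)=-Az_{T^c}$, we get $\|z-x\|\le(1+3/c)\sigma(z)$. ∎

Call a pair $(x,z)$ with $0\neq z-x\in N$ **stuck** if (b) fails. It remains to exclude stuck pairs.

## 3. Limits of stuck pairs

The next lemma shows that adversarial weights create only boundedly many small eigenvalues.

**Lemma 6.** For every $R_0$ and $\varepsilon\in(0,1)$ there is $r$, independent of $\delta$, such that the following holds w.h.p. For every diagonal matrix $D$ with diagonal entries in $\{1,\dots,R_0\}$, the form $u^\top Du$ on $N$ has at most $r$ eigenvalues below $m/\operatorname{tr}D^{-1}-2\varepsilon$.

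*Proof.* Fix $D$ and put $b=m/\operatorname{tr}D^{-1}-\varepsilon$. The set of unit vectors with $u^\top Du\le b$ is empty or has Gaussian width at most
$$\sqrt{b\operatorname{tr}D^{-1}}\le\sqrt{m-\varepsilon n/R_0}.$$
By (F1), w.h.p. $D-bI$ is positive semidefinite on $N$.

Let $\Pi$ be the projection onto $N$, and let $F(N)$ be the Frobenius distance from $\Pi(D-bI)\Pi$ to the positive semidefinite cone. This function is $4(R_0+1)$-Lipschitz in the sense of (F2), and it vanishes w.h.p. For a large constant $t=t(R_0)$, (F2) and a union bound give $F\le t$ for all $R_0^n$ choices of $D$. Each eigenvalue below $b-\varepsilon$ contributes at least $\varepsilon^2$ to $F^2$. So $r=\lceil t^2/\varepsilon^2\rceil$ works. ∎

### The limiting construction

Suppose the recovery claim of one of the three theorems is false. Choose parameters as follows.

* For Theorem 1, take $\delta_j=\delta$ and $\mu_j=\mu_S+1/j$.
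* For Theorem 2, take counterexamples $\delta_j\to1$ and $\mu_j=0.3$.
* For Theorem 3, take $\delta_j=\delta$ and $\mu_j=\mu_W+1/j$.

Take powers of two $R_j\to\infty$, large enough for Lemma 5. For each large $j$, the probability that a stuck pair exists does not tend to zero with $n$. In the case of Theorem 3, the signal in this pair is supported in a deterministic set $S$ of size $k$, and $s_ix_i\ge0$ for deterministic signs $s_i=\pm1$. In the other cases, let $S\supset\operatorname{supp}x$ be any set of size $k$.

An event whose probability does not tend to zero meets any finite intersection of w.h.p. events, for arbitrarily large $n$. We use only countably many w.h.p. events, since their parameters can be taken rational. At stage $j$, impose the first $j$ of them.

This gives a **deterministic** sequence of stuck pairs, with $n=n_j\to\infty$, along which each of these events eventually holds. We drop the index $j$.

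Put $h=z-x$. Being stuck is invariant under positive rescaling. We always normalize so that $\|h\|^2/n$ stays between two positive constants.

For a uniformly random index $i$, pass to a subsequence on which $(h_i,z_i,U_i,1_{i\in S})$ converges in law to $(H,Z,U,1_{\mathcal S})$, allowing $Z=\pm\infty$. For Theorem 3, include $s_i$, with limit $s$. Then
$$\mathbb P(\mathcal S)=\lim\mu_j,\qquad Z=H\ \text{ on }\mathcal S^c.$$
The variable $U$ is uniform on $(0,1]$. By Helly's theorem applied to the sorted vectors $z$, we may assume that $Z$ is a nondecreasing function of $U$. Averages of Lipschitz functions of $h_i$ converge, since second moments are bounded.

**Proposition 7.** We have
$$\mathbb E[H\mid Z]=0.\tag{2}$$
If the $h_i^2$ are uniformly integrable, then $Q=\mathbb E[H^2\mid Z]$ satisfies
$$(\mathbb E\sqrt Q)^2\ge\delta\,\mathbb EQ>0,\qquad\text{where }\delta=\lim\delta_j.\tag{3}$$

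*Proof.* Fix a power of two $R_0$ and $w\in\mathcal W_{R_0}$. Since $h\in N$ and the pair is stuck,
$$\Big|\sum_iw(U_i)h_i\Big|\le R_0\sqrt n\,\|h\|/R_j=o(n).$$
So $\mathbb E[w(U)H]=0$. Differences of such functions $w$ include the indicators of all dyadic intervals. Hence $\mathbb E[H\mid U]=0$, which gives (2).

Take $r$ from Lemma 6. For large $j$, the projection of $h$ onto the bottom $r$ eigenvectors for $w$ has squared norm at most $r\|h\|^2/R_j^2=o(n)$. Passing to the limit and letting $\varepsilon\to0$ gives
$$\mathbb E[w(U)H^2]\;\mathbb E[1/w(U)]\ge\delta\,\mathbb EH^2.$$
By homogeneity and dominated convergence, this holds for every measurable $w$ bounded above and away from zero. Choose $w(U)=\max\{\eta,(Q+\eta)^{-1/2}\}$. The left side is then at most $(\mathbb E\sqrt Q+\eta\mathbb EQ)\,\mathbb E\sqrt{Q+\eta}$. Let $\eta\to0$. ∎

**Lemma 8.** No pair $(H,Z)$ satisfies (2), (3) and all of the following:

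1. $\mathbb P(Z\ne0)\le\delta$, and $H=0$ almost surely on $\{Z=0\}$;
2. $H\operatorname{sign}Z\le|Z|$ almost surely;
3. $H$ is sub-Gaussian;
4. $\limsup_{t\downarrow0}\,t^2\log\mathbb P(0<|Z|\le t)=0$.

*Proof.* By condition 1 and Cauchy–Schwarz,
$$(\mathbb E\sqrt Q)^2\le\mathbb P(Z\neq0)\,\mathbb EQ\le\delta\,\mathbb EQ.$$
By (3), equality holds. So $Q$ equals a constant $Q_0>0$ on $\{Z\ne0\}$. On that event, (2) and condition 2 give
$$\mathbb E[\,|H|\mid Z]=2\,\mathbb E[(H\operatorname{sign}Z)_+\mid Z]\le2|Z|.$$
Put $\tau=\mathbb P(0<|Z|\le t)$. For every $b>0$,
$$Q_0\tau=\mathbb E[H^2;\,0<|Z|\le t]\le2bt\tau+\mathbb E[H^2;\,|H|>b].$$
Taking $b=Q_0/(4t)$ and using condition 3 gives $\tau\le Ce^{-c/t^2}$. This contradicts condition 4. ∎

## 4. Proofs of Theorems 2 and 3

### Proof of Theorem 2

Normalize $\|h\|^2=n$, and let $\xi$ be a standard Gaussian vector. Consider all $u$ with $\|u\|^2=n$ whose empirical law is at Wasserstein-2 distance at least $\eta$ from $N(0,1)$. W.h.p., all of them satisfy
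$$\langle\xi,u\rangle=\tfrac12\big(\|\xi\|^2+\|u\|^2-\|\xi-u\|^2\big)\le n\big(1-\eta^2/2+o(1)\big).$$
Gaussian concentration turns this into a bound on the width. By (F1), if $\delta$ is close enough to 1, then w.h.p. $N$ contains no such $u$.

Thus $H\sim N(0,1)$ and the $h_i^2$ are uniformly integrable. Now (3), with $\delta=1$, forces $Q\equiv1$.

Let $P_\pm(u)=1-u^2\pm u$. Then $\mathbb E[P_\pm(H)\mid Z]=0$, so $\mathbb E[P_\pm(H)\operatorname{sign}P_\pm(Z)]=0$. Since $Z=H$ off $\mathcal S$,
$$\mathbb E[|P_\pm(H)|;\mathcal S^c]\le\mathbb E[|P_\pm(H)|;\mathcal S].$$
Averaging the two inequalities gives
$$\mathbb E[f(H);\mathcal S^c]\le\mathbb E[f(H);\mathcal S],\qquad f(u)=\max\{|1-u^2|,|u|\}.\tag{4}$$

Let $t=1.03643\ldots$ satisfy $\mathbb P(|G|>t)=0.3$. We have $f\le t$ on $[-t,t]$ and $f\ge t$ elsewhere. So among events of probability $0.3$, the event $\{|H|>t\}$ maximizes the right side of (4) and minimizes the left side. With $\rho$ the normal density and $a=(1+\sqrt5)/2$, direct integration gives
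$$\mathbb E[f(G);|G|>t]=2\big(\rho(t)+\rho(a)/a\big)<0.5996,$$
$$\mathbb E[f(G);|G|\le t]=2\big(a\rho(1/a)-\rho(t)\big)>0.6001.$$
Here $\rho(t)\approx0.233159$, $\rho(a)\approx0.107749$ and $\rho(1/a)\approx0.329585$. This contradicts (4). ∎

### Proof of Theorem 3

Let $\mu=\mu_W$, and let $\lambda>0$ attain the minimum in (1). Stationarity in $\lambda$ and Gaussian integration by parts give
$$\mu\lambda=(1-\mu)\mathbb E(|G|-\lambda)_+,\qquad\delta=\mu+(1-\mu)\mathbb P(|G|>\lambda).\tag{5}$$
In particular $\mu_W<\delta$, as Lemma 5 requires. Normalize $\|h\|^2=\delta n$. Put
$$L(u)=\langle s_S,u_S\rangle+\|u_{S^c}\|_1,\qquad\operatorname{soft}(t)=\operatorname{sign}(t)(|t|-\lambda)_+.$$

On $\mathcal S$ we have $sZ\ge sH$. This implies $H\operatorname{sign}Z\ge sH$, with equality only if $sZ>0$ or $H=0$. By (2),
$$0=\mathbb E[H\operatorname{sign}Z]\ge\mathbb E[sH;\mathcal S]+\mathbb E[|H|;\mathcal S^c]=\lim L(h)/n.\tag{6}$$

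We next identify the law of $H$. Let $K$ consist of the vectors $u$ with $\|u\|^2=\delta n$ and $L(u)\le\varepsilon n$ for which at least one of the following Wasserstein-2 distances is at least $\eta$:

* from the empirical law of $(s_iu_i)_{i\in S}$ to the law of $G-\lambda$;
* from the empirical law of $(u_i)_{i\notin S}$ to the law of $\operatorname{soft}(G)$.

For a standard Gaussian vector $\xi$, put $u_i^*=\xi_i-\lambda s_i$ on $S$ and $u_i^*=\operatorname{soft}(\xi_i)$ off $S$. Then $\langle\xi-u^*,u\rangle\le\lambda L(u)$.

Suppose $|k/n-\mu|\le\varepsilon$. Then w.h.p. $\|u^*\|^2/n=\delta+O(\varepsilon)$, and $\|u-u^*\|^2\ge2c\eta^2n$ for all $u\in K$, where $c=c(\mu)>0$. Therefore
$$\sup_{u\in K}\langle\xi,u\rangle\le n\big(\delta-c\eta^2+O(\varepsilon)\big).$$
If $\varepsilon$ is small in terms of $\eta$, (F1) shows that w.h.p. $N$ misses $K$.

Together with (6), this shows that the $h_i^2$ are uniformly integrable, that $sH$ has the law of $G-\lambda$ given $\mathcal S$, and that $H$ has the law of $\operatorname{soft}(G)$ given $\mathcal S^c$.

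By (5), equality holds in (6). Thus $sZ>0$ almost surely on $\mathcal S$. It follows that $\{Z=0\}=\mathcal S^c\cap\{H=0\}$, which has probability $1-\delta$ by (5). On $\mathcal S$ we have $H\operatorname{sign}Z=sH\le|Z|$. Finally, $H$ is sub-Gaussian, and $\mathbb P(0<|Z|\le t)\ge c't$ for small $t$. This contradicts Lemma 8. ∎

## 5. The strong ℓ₁ threshold and its extremal vectors

At the strong threshold, the law of $H$ comes from a nonconvex problem and is not explicit. This section establishes the properties of that law which Lemma 8 needs.

On an enlarged probability space, write $N=\operatorname{range}B$, where $B$ is an $n\times d$ standard Gaussian matrix. W.h.p. all singular values of $B$ lie in $[c\sqrt n,3\sqrt n]$.

Let $W$ be a standard Brownian motion. For a bounded nondecreasing $\gamma:[0,1]\to[0,\infty)$, define
$$V(f,\gamma)=\sup_v\mathbb E\Big[f\Big(W_1+\int_0^1\gamma v\,dt\Big)-\frac12\int_0^1\gamma v^2\,dt\Big],$$
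where $v$ ranges over progressively measurable controls of finite expected cost. If $f$ is $L$-Lipschitz, clipping $v$ to $[-L,L]$ does not decrease the payoff.

**Theorem P** ([10, main theorem], predicted in [15, 16]). For bounded continuous $f$, with $d\theta$ the uniform probability measure on $S^{d-1}$,
$$\frac1n\log\int e^{\sum_if((B\theta)_i)}\,d\theta\ \longrightarrow\ p(f):=\inf_\gamma\{V(f,\gamma)+(1-\delta)\mathsf S(\gamma)\}$$
in probability. The infimum is over nondecreasing $\gamma:[0,1]\to[0,1]$, and
$$\mathsf S(\gamma)=\frac12\int_0^1\Big(\frac1{\int_t^1\gamma}-\frac1{1-t}\Big)dt\in[0,\infty].$$

For an $L$-Lipschitz function $\varphi$, put
$$g_n(\varphi)=\max_{\|\theta\|=1}\frac1n\sum_i\varphi((B\theta)_i).$$
For $\beta\ge1$, let $\varphi^\beta$ be $\varphi$ composed with clipping to $[-\beta,\beta]$.

When $\|B\|\le3\sqrt n$, the objective is $3L$-Lipschitz in $\theta$, and clipping changes it by at most $9L/(4\beta)$. A spherical cap of radius $1/\beta$ has measure at least $(3\beta)^{-d}$. Hence Theorem P implies that $g_n(\varphi)$ converges in probability to a constant $g(\varphi)$, with
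$$\big|g(\varphi)-p(\beta\varphi^\beta)/\beta\big|\le(6L+\log3\beta)/\beta.\tag{7}$$

The relevant potentials are
$$\varphi_\kappa(u)=\max\{-|u|,\,|u|-2\kappa\},\qquad\text{for which}\quad\sum_i\varphi_\kappa(h_i)=\max_S\{\Lambda_S(h)-2\kappa|S|\}.\tag{8}$$

**Proposition 9.** We have
$$\mu_S(\delta)=\max_{\kappa>0}\frac{-g(\varphi_\kappa)}{2\kappa}.$$
For every $\mu>\mu_S$, w.h.p. basis pursuit fails on some $\lfloor\mu n\rfloor$-sparse vector.

*Proof.* The function $g_\kappa=g(\varphi_\kappa)$ is continuous on $\mathbb R$ and bounded on $[0,\infty)$. Also $g_0>0$, and $g_\kappa=g_0-2\kappa$ for $\kappa\le0$. Put $\mu^\circ=\sup_{\kappa>0}(-g_\kappa/2\kappa)\ge0$. By (8) and the null space property, $\mu_S\ge\mu^\circ$.

Fix $\mu\in(\mu^\circ,1)$. The function $g_\kappa+2\kappa\mu$ is positive on $\mathbb R$ and tends to infinity at both ends. Let $a>0$ be its minimum. With $\bar u=\min(|u|,\beta)$, put
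$$f_\kappa(u)=\log\big(e^{-\beta\bar u}+e^{\beta(\bar u-2\kappa)}\big),\qquad\pi(\kappa)=p(f_\kappa)/\beta+2\kappa\mu.$$
The function $f_\kappa$ is within $\log2$ of $\beta\varphi_\kappa^\beta$. By (7), for large fixed $\beta$, the function $\pi$ has a minimizer $\kappa_0$, and $\pi(\kappa_0)\ge a/2$.

We claim that, for $\gamma\le1$ and bounded Lipschitz $f,\psi$,
$$V(f+\psi,\gamma)+V(f-\psi,\gamma)\le2V(f,\gamma)+\|\psi\|_\infty^2.\tag{9}$$
Since controls can be taken bounded, $V$ is continuous in $\gamma\in L^1$. So it suffices to treat a step function with values $\gamma_i$ on intervals of lengths $\ell_i$. In that case $V$ is given by the standard Cole–Hopf recursion [10, §3]
$$F\mapsto\gamma_i^{-1}\log\mathbb E\,e^{\gamma_iF(\cdot+\sqrt{\ell_i}G)},$$
read as an expectation when $\gamma_i=0$.

Differentiate the recursion with terminal function $f+\varepsilon\psi$. Under the tilted transition laws, the first derivatives in $\varepsilon$ form a martingale ending at $\psi$. The second derivative of $V$ is the sum of the variances of its increments, weighted by $\gamma_i\le1$. This is at most $\|\psi\|_\infty^2$, which proves (9).

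Uniformly in $u$, we have $f_{\kappa_0\pm\varepsilon}=f_{\kappa_0}\pm\varepsilon\,\partial_\kappa f_{\kappa_0}+O_\beta(\varepsilon^2)$. Apply (9) to nearly optimal $\gamma$ for $p(f_{\kappa_0})$. Since $\kappa_0$ minimizes $\pi$, this gives
$$0\le\pi(\kappa_0\pm\varepsilon)-\pi(\kappa_0)\le C_\beta\varepsilon^2.\tag{10}$$

The partition function of $f_\kappa$ is
$$\sum_S\int\exp\Big(\beta\big[\Lambda_S(\overline{B\theta})-2\kappa|S|\big]\Big)\,d\theta.$$
Fix $\eta>0$. By (10) and Chernoff's bound with small $\varepsilon$, the terms with $\big||S|/n-\mu\big|>\eta$ w.h.p. form an exponentially small fraction of this sum at $\kappa_0$. There are only $2^n$ sets $S$. So w.h.p. some $\theta$ and some $S$ with $\big||S|/n-\mu\big|\le\eta$ satisfy
$$\Lambda_S(B\theta)/n\ge\pi(\kappa_0)-2|\kappa_0|\eta-3/\beta-o(1).$$
This is positive if $\beta$ is large and then $\eta$ is small. Thus basis pursuit fails w.h.p. at every sparsity ratio above $\mu^\circ$, and $\mu_S=\mu^\circ$.

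The supremum is attained because $\mu_S>0$, while $-g_\kappa/2\kappa$ tends to $-\infty$ as $\kappa\downarrow0$ and to $0$ as $\kappa\to\infty$. ∎

From now on, fix a maximizing $\kappa$ and write $\varphi=\varphi_\kappa$. Thus $g(\varphi)=-2\kappa\mu_S<0$.

**Proposition 10.** Let $\nu$ be a probability law with finite first moment. Suppose $\int\varphi\,d\nu=g(\varphi)$, and $\int f\,d\nu\le g(f)$ for all Lipschitz $f$. Then $\nu$ is sub-Gaussian, and
$$\limsup_{t\downarrow0}\,t^2\log\nu((0,t])=0.$$

*Proof.* **Step 1: comparison with controlled diffusions.** For each integer $\beta$, choose $\gamma_\beta$ such that $\gamma_\beta/\beta$ attains the infimum defining $p(\beta\varphi^\beta)$ to within 1. Rescaling the control gives $V(\beta f,\gamma/\beta)=\beta V(f,\gamma)$. Since $\mathsf S\ge0$, (7) gives $V(\varphi^\beta,\gamma_\beta)<0$ for large $\beta$.

A constant control with total drift $b=\min(\beta,\int\gamma_\beta)$ has payoff at least $b/2-2\kappa-1$. Hence, for large $\beta$,
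$$\int_0^1\gamma_\beta\le\Gamma:=4\kappa+2.$$
By Helly's theorem, pass to a subsequence such that, for every $q<1$,
$$\gamma_\beta(q)\to\gamma(q),\qquad c_\beta(q):=\int_q^1\gamma_\beta\to c(q).$$
The limit $\gamma$ is integrable, by Fatou's lemma. Each $c_\beta(q)$ is positive, since $\mathsf S(\gamma_\beta/\beta)<\infty$. Put $c_*=\lim_{q\uparrow1}c(q)$.

For a control with $|v|\le2$, put $X_q=W_q+\int_0^q\gamma_\beta v$ and $Y=X_1$. Define its regret by
$$r(v)=V(\varphi,\gamma_\beta)-\mathbb E\Big[\varphi(Y)-\frac12\int_0^1\gamma_\beta v^2\Big]\ge0.$$
Since $|Y|\le|W_1|+2\Gamma$, clipping the argument of a potential at $\beta$ has a vanishing effect on payoffs.

Let $\psi$ be bounded and 1-Lipschitz. Using $\gamma_\beta/\beta$ as a trial function for $\varphi+\psi$, we obtain
$$\int\psi\,d\nu\le g(\varphi+\psi)-g(\varphi)\le\liminf_\beta\ \sup_{|v|\le2}\big\{\mathbb E\psi(Y)-r(v)\big\}.\tag{11}$$
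In particular, $\nu(|u|\ge b+1)\le\mathbb P(|W_1|\ge b-2\Gamma)$. So $\nu$ is sub-Gaussian.

In the remaining steps, fix $q<1$ and write $\omega=\sqrt{1-q}$, $\xi=W_1-W_q$ and $c=c_\beta(q)$. Call $\varphi(Y)-\frac12\int_q^1\gamma_\beta v^2$ the *remaining payoff*. The regret is at least the expected gain from any modification of the control after time $q$.

**Step 2: $c_*<\kappa$.** Suppose not. Then $c\ge\kappa-o(1)$ as $\beta\to\infty$. Put
$$\Psi(y)=\varphi(y)-(y-X_q)^2/(2c).$$
By Cauchy–Schwarz, the remaining payoff is at most $\Psi(Y-\xi)+|\xi|$. A constant continuation aimed at a maximizer of $\Psi$ earns at least $\max\Psi-|\xi|$.

For $y\in[0,2\kappa]$, compare $\Psi(y)$ with the linear interpolation of $\Psi(0)$ and $\Psi(2\kappa)$. Since $\varphi(0)=\varphi(2\kappa)=0$ and $-\varphi(y)=\min(y,2\kappa-y)$,
$$\max\Psi-\Psi(y)\ge-\varphi(y)-\frac{y(2\kappa-y)}{2c}\ge\frac{\varphi(y)^2}{2\kappa}-o(1).$$
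The symmetric bound holds on $[-2\kappa,0]$.

The function $\psi=\min(\varphi,0)^2/(2\kappa)$ is 1-Lipschitz and vanishes outside $[-2\kappa,2\kappa]$. So $r(v)\ge\mathbb E\psi(Y)-3\omega-o(1)$, uniformly in $v$. By (11), $\int\psi\,d\nu\le3\omega$. Letting $q\uparrow1$ shows that $\varphi\ge0$ holds $\nu$-almost everywhere. This contradicts $\int\varphi\,d\nu<0$.

**Step 3: mass near zero.** Fix $\kappa'\in(c_*,\kappa)$ and put $t=2\omega\sqrt{\log(1/\omega)}$. There is $\zeta>0$ such that, for all $q$ close to 1 and then all large $\beta$,
$$\frac1{2c}-\frac1{2\kappa'}\ge\zeta,\qquad4t\le\kappa-\kappa'.$$
Define
$$a=X_q-c,\qquad E=\{2t\le a\le3t\},\qquad\Delta=\int_q^1\gamma_\beta(v+1).$$
Then $Y=a+\xi+\Delta$. We use the three inequalities
$$\varphi(y)\le-y+2(y-\kappa)_+,\qquad\frac12\int_q^1\gamma_\beta v^2\ge\frac{\Delta^2}{2c}-\Delta+\frac c2,\qquad2(\Delta-\kappa')_+\le\frac{\Delta^2}{2\kappa'}.$$
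They show that, on $E$, the remaining payoff is at most
$$-a-\xi-c/2-\zeta\Delta^2+2(\xi-t)_+.$$
On $E$, the continuation $v\equiv-1$ earns
$$\varphi(a+\xi)-c/2\ge-a-\xi-c/2-2(-\xi-t)_+.$$
The increment $\xi$ is independent of $E$, and $2\mathbb E(|\xi|-t)_+\le2\omega^3$. Switching to this continuation on $E$ therefore shows that
$$\zeta\,\mathbb E[\Delta^2;E]\le r(v)+2\omega^3\,\mathbb P(E).$$
As $q\uparrow1$, both $\omega^3/t^2$ and $\mathbb P(|\xi|>t/2)$ tend to zero. So for $q$ close to 1, Markov's inequality gives
$$\mathbb P(t\le Y\le4t)\ge\tfrac12\mathbb P(E)-\frac{4r(v)}{\zeta t^2}.\tag{12}$$

It remains to bound $\mathbb P(E)$ from below. By monotonicity, $\int_0^q(\gamma_\beta v)^2\le4\Gamma\gamma_\beta(q)$. Girsanov's theorem gives a measure $\mathbb P'$ under which $X_q\sim N(0,q)$, with
$$\mathbb E(d\mathbb P'/d\mathbb P)^2\le e^{4\Gamma\gamma_\beta(q)}.$$
Since $c+3t\le\kappa$, we have $\mathbb P'(E)\ge c_0t$ for a constant $c_0=c_0(\kappa)>0$. By Cauchy–Schwarz,
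$$\mathbb P(E)\ge c_0^2t^2e^{-4\Gamma\gamma_\beta(q)}.$$

Choose a Lipschitz function $\chi$ with $1_{[t,4t]}\le\chi\le1_{(0,5t]}$. Apply (11) to $\psi=-\varepsilon\chi$, where $\varepsilon$ is small enough that $\psi$ is 1-Lipschitz and $4\varepsilon\le\zeta t^2$. With (12), this gives
$$\nu((0,5t])\ge\tfrac12c_0^2\,t^2e^{-4\Gamma\gamma(q)}.$$
Finally, $t^2=2(1-q)\log\frac1{1-q}$, so $t^{-2}$ is not integrable near $q=1$. Since $\gamma$ is integrable, $\liminf_{q\uparrow1}t^2\gamma(q)=0$. The proposition follows. ∎

We also need to show that nearly extremal vectors cannot keep a fixed share of their squared norm on a few coordinates.

**Lemma 11.** For every $a>0$ there is $\varepsilon>0$ such that w.h.p. there are no $h\in N$ and index sets $S,I$ satisfying
$$\|h\|^2=n,\quad\mu_Sn\le|S|\le(\mu_S+\varepsilon)n,\quad\Lambda_S(h)\ge-\varepsilon n,\quad|I|\le\varepsilon n,\quad\|h_I\|\ge a\sqrt n.$$

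*Proof.* Choose $\eta$ small in terms of $a$ and $\mu_S$, and then $\varepsilon$ much smaller. Fix $I$, and let $E_I$ be the event that suitable $h$ and $S$ exist.

Independently of $N$, choose a uniformly random set $J$ of $\lceil\eta n\rceil$ indices and a Haar rotation $O$ of the coordinates in $I\cup J$. Then $ON$ has the same law as $N$.

Condition on $N\in E_I$ and fix witnesses $h,S$. With conditional probability at least $1/2$,
$$\|h_J\|_1\le4\eta n\qquad\text{and}\qquad\|(Oh)_{I\cup J}\|_1\ge\tfrac12a\sqrt\eta\,n.$$
The first bound follows from Markov's inequality. The second holds w.h.p., because $(Oh)_{I\cup J}$ is uniform on a sphere of radius at least $a\sqrt n$ in dimension at least $\eta n$.

Remove from $S$ the $\lceil3\eta n\rceil$ indices with smallest $|h_i|$. Their ℓ₁ mass is at most $4\eta n/\mu_S$. Add $I\cup J$, and call the resulting set $S'$. Then $|S'|\le(\mu_S-\eta)n$, and
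$$\Lambda_{S'}(Oh)/n\ge\tfrac12a\sqrt\eta-\varepsilon-\sqrt\varepsilon-4\eta-8\eta/\mu_S\ge\tfrac14a\sqrt\eta.$$
The function
$$F(N)=\max\{\Lambda_{S'}(u)/n:\ u\in N,\ \|u\|^2=n,\ |S'|\le(\mu_S-\eta)n\}$$
is 1-Lipschitz in the sense of (F2). It is negative w.h.p., by the definition of $\mu_S$. Hence $\mathbb P(E_I)\le2Ce^{-ca^2\eta n/16}$. A union bound over the at most $(e/\varepsilon)^{\varepsilon n}$ sets $I$ finishes the proof. ∎

## 6. Proof of Theorem 1

The failure of basis pursuit is part of Proposition 9. Suppose the claim about $\mathcal D_R$ is false, and take the limiting construction of Section 3. Normalize so that $h=B\theta$ with $\|\theta\|=1$.

We may assume that $g_n(f)\to g(f)$ along the sequence for every Lipschitz $f$. It suffices to impose this on a countable dense family, because
$$|g_n(f)-g_n(\tilde f)|\le10\sup_u\frac{|f(u)-\tilde f(u)|}{1+u^2}.$$
We now verify the hypotheses of Lemma 8.

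**The error is extremal.** For each $\varepsilon>0$, the null space property of order $(\mu_S-\varepsilon)n$ eventually holds. Since $|S|/n\to\mu_S$, Cauchy–Schwarz gives
$$\Lambda_S(u)\le o(\sqrt n)\,\|u\|\qquad\text{uniformly over }u\in N.\tag{13}$$
On the other hand, (2) gives
$$\mathbb E[|H|;\mathcal S^c]=-\mathbb E[H\operatorname{sign}Z;\mathcal S]\le\mathbb E[|H|;\mathcal S].$$
By (13), equality holds. So $\Lambda_S(h)=o(n)$, and $H\operatorname{sign}Z=-|H|$ on $\mathcal S$. This proves condition 2, and shows that $H=0$ on $\{Z=0\}$.

Lemma 11 now shows that the $h_i^2$ are uniformly integrable. Therefore (3) holds.

**Tails and small entries.** By (8),
$$g(\varphi)\ge\mathbb E\varphi(H)\ge\mathbb E[|H|-2\kappa;\mathcal S]-\mathbb E[|H|;\mathcal S^c]=-2\kappa\mu_S=g(\varphi).$$
Equality holds throughout. So Proposition 10 applies to the law of $H$, and $|H|\ge\kappa$ almost surely on $\mathcal S$. In particular, $Z=H$ whenever $|H|<\kappa$. Conditions 3 and 4 follow, and $\{Z=0\}=\{H=0\}$ almost surely.

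**Size of the support.** It remains to prove that $\mathbb P(H\ne0)\le\delta$.

Fix $\eta>0$. If $|T|\ge m+\eta n$, then $N\cap\mathbb R^T$ is a uniformly random subspace of $\mathbb R^T$ of dimension at least $\eta n$. By the beta density, the projection of a fixed unit vector onto it has norm at most $b<1$ with probability at most $2^nb^{\eta n}$. A union bound over at most $3^n$ choices shows that, w.h.p., for all such $T$ and all $\chi\in\{\pm1\}^T$, the projection of $\chi$ onto $N\cap\mathbb R^T$ has squared norm at least $c_\eta n$, where $c_\eta>0$.

Suppose $\mathbb P(H\ne0)>\delta$. Then for some $t,\eta>0$, the set $T=\{i:|h_i|>t\}$ eventually has size at least $m+\eta n$. Put $\chi_i=\operatorname{sign}h_i$ on $T\cap S$ and $\chi_i=-\operatorname{sign}h_i$ on $T\setminus S$. Let $u$ be the projection of $\chi$ onto $N\cap\mathbb R^T$, so that
$$c_\eta n\le\langle\chi,u\rangle=\|u\|^2\le n.$$
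Accounting for coordinates that change sign, and using $2(a-1)_+\le a^2/2$, we get
$$\Lambda_S(h+tu)\ge\Lambda_S(h)+t\|u\|^2-2t\sum_i(|u_i|-1)_+\ge\tfrac12t\,c_\eta n-o(n).$$
This contradicts (13), so condition 1 holds.

The pair $(H,Z)$ now satisfies (2), (3) and all four conditions of Lemma 8, which is impossible. Theorem 1 follows. ∎
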